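\documentclass[12pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Xb}{\overline X}
\newcommand{\db}{\overline\partial}
\newcommand{\q}{\mathbf q}
\newcommand{\N}{\mathsf N}
\newcommand{\PP}{\mathsf P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\sumc}{\sum_{\rm cusps}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\dv}{div}
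\DeclareMathOperator{\vol}{vol}

\title{Quillen metric for Hilbert modular surfaces\\ and arithmetic Riemann--Roch theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} We prove an arithmetic Riemann--Roch theorem for non-compact Hilbert modular surfaces with their invariant metrics. The analytic torsion is defined from the $L^2$-eigenvalues alone. Each cusp contributes the derivative at zero of a partial zeta function of the real quadratic field, and an elementary term in its unit. This is the secondary analogue of Hirzebruch's formula for the cusp contribution to the arithmetic genus.

The theorem follows from an exact comparison, with no undetermined constant, between the Quillen metric of the invariant metric and that of a smooth metric on a toroidal compactification. We also obtain an arithmetic Hilbert--Samuel formula for Hilbert cusp forms with error $O(e^{-c\sqrt k})$ in the weight $k$.

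\tableofcontents

\section{Introduction}

The subject of this article is the contribution of the cusps of a Hilbert modular surface to the arithmetic Riemann--Roch formula.

The theorem of Gillet--Soul\'e \cite{GS} computes the determinant of cohomology, with its Quillen metric, when all the metrics are smooth. The invariant metrics of a non-compact Shimura variety are singular at infinity, and the Laplacian has continuous spectrum. Burgos Gil, Kramer and K\"uhn \cite{BKK} extended arithmetic intersection theory to such metrics. For curves, Riemann--Roch theorems were obtained by Freixas \cite{Fr}, Freixas--von Pippich \cite{FP} and Finski \cite{F2,F3}. In particular, the compact perturbation theorem of \cite{F3} compares a cusped metric with a smooth one and determines the universal constant attached to a cusp. We solve the corresponding problem for Hilbert modular surfaces. Here the cusps are not all alike, and the constant becomes an arithmetic invariant.

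Let $F$ be a real quadratic field, $\Gamma\subset PSL_2(F)$ a torsion-free congruence subgroup, and $X=\Gamma\backslash\HH^2$. At a cusp we choose coordinates in which the stabilizer is $M\rtimes V$. Here $M\subset\R^2$ is a lattice of covolume one, and $V$ is generated by $(z_1,z_2)\mapsto(\varepsilon z_1,\varepsilon^{-1}z_2)$, $\varepsilon>1$. For $\mu$ in the dual lattice $M^*$ we put
\[
y_j=4\pi\operatorname{Im}z_j,\quad \Nm y=y_1y_2,\quad \q^\mu=e^{2\pi i\langle\mu,z\rangle},\quad \Omega=(2\pi i)^2dz_1\wedge dz_2 .
\]
The neighborhoods $U(Y)=\{\Nm y>Y\}/M\rtimes V$ are embedded and disjoint for $Y\ge Y_1$. The torus $\R^2/M$ acts locally on them. Let $M^*_+$ be the set of $\mu$ with positive coordinates. We attach to the cusp the function and the numbers
\begin{equation}\label{delta}
\zeta_+(s)=\sum_{\mu\in M_+^*/V}(\Nm\mu)^{-s},\qquad
\delta_k=(k+1)\,\zeta_+'(0)+\log\big(\varepsilon^{\frac{k+1}2}-\varepsilon^{-\frac{k+1}2}\big).
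\end{equation}

Let $\Xb=X\cup D$ be a smooth toroidal compactification. Each cusp is replaced by a cycle of rational curves $D_v$, which we take of length at least three. Let $K$ be the canonical bundle, and let $\omega$ be the formal square root of $K(D)$. We give $X$ the invariant K\"ahler form $w=-dd^c\log\Nm y$. It induces a metric $h$ on $\omega$, equal to $\Nm y$ in the frame $\Omega^{1/2}$, and $c_1(\omega,h)=w$. For even $k\ge0$, the sections of $K\otimes\omega^k$ are the cusp forms of parallel weight $k+2$. We write
\[
\lambda_k=\bigotimes_q\det H^q(\Xb,K\otimes\omega^k)^{(-1)^q}.
\]
Let $m_q(\lambda)$ be the dimension of the $L^2$-eigenspace of the Kodaira Laplacian on $(0,q)$-forms with values in $K\otimes\omega^k$, for the eigenvalue $\lambda$. It is finite \cite{Mu}.

\begin{thm}[Analytic torsion]\label{thmT}
The $L^2$-cohomology of $K\otimes\omega^k$ is $H^\bullet(\Xb,K\otimes\omega^k)$. The series
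$\zeta_X(s)=\sum_{\lambda>0}(m_1(\lambda)-2m_2(\lambda))\lambda^{-s}$
converges for $\operatorname{Re}s>2$. It extends meromorphically to $\operatorname{Re}s>-1/2$ and is regular at $0$.
\end{thm}

We can therefore set $T_k=\zeta_X'(0)$ and define the \emph{Quillen metric} $h_Q^{\hyp}=e^{T_k}h_{L^2}$ on $\lambda_k$, exactly as in the compact case.

We compare it with the Quillen metric of a \emph{cap}. This is a K\"ahler metric $g$ on $\Xb$ which is torus-invariant near $D$ and is the invariant metric outside the sets $U(Y_0)$, where $Y_0\ge10^5Y_1$. Caps are constructed in Section \ref{seccap}. Any other K\"ahler metric on $\Xb$ is related to a cap by the anomaly formula of \cite{BGS}.

Let $J=\|\Omega\|_g^{-2}$. On $D_v$ let $J_v=\|d\log\q\|_g^{-2}$, where $\q$ is the toric coordinate, and let $N_v$ be the normal bundle. At a double point $Q$ of $D$ let $J_Q=\|d\q_1\wedge d\q_2\|_g^{-2}$, where $\q_1,\q_2$ are the toric coordinates. With $\varrho=2\zeta'(-1)-\frac1{12}$, we put for each cusp
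\begin{equation}\label{B}
B_g=-\frac1{24}\Big[\int\log J\;c_2(g)+\sum_v\int_{D_v}\log J_v\;c_1(N_v)+\sum_Q\log J_Q\Big]-\frac\varrho2\int c_1(g)^2 .
\end{equation}
The first and last integrals are over $U(Y_1)$. The number $B_{\hyp}$ is given by these two integrals alone, taken for the invariant metric.

Finally, let $h_0$ be a smooth metric on $\omega$ over $\Xb$. We take it equal to $h$ outside the $U(Y_1)$, torus-invariant inside, and equal to $1$ on the $U(2Y_1)$. Let $\alpha=\log(h/h_0)$.

\begin{thm}[Compact perturbation theorem]\label{thmA}
For every even $k\ge0$,
\begin{equation}\label{main}
\log\frac{h_Q^{\hyp}}{h_Q(g,h_0^k)}=I(k)+\sumc\big(B_{\hyp}-B_g+\delta_k\big).
\end{equation}
Here $I(k)$ is the Bott--Chern integral, computed with the invariant metric on $TX$,
\[
I(k)=\int_0^kd\tau\int_X\alpha\,\ch(K)\Td(TX)\,e^{kc_1(\omega,h_0)-\tau dd^c\alpha}.
\]
\end{thm}

We pass to the arithmetic statement. Let $\mathcal A$ be a ring of $S$-integers in a number field. Let $\mathcal X$ be regular, projective and flat over $\mathcal A$, with a divisor $\mathcal D$. We suppose that every complex fiber of $(\mathcal X,\mathcal D)$ is a disjoint union of pairs $(\Xb,D)$ as above, and that:
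\begin{enumerate}
\item[(i)] along $\mathcal D$, the scheme $\mathcal X$ is formally the quotient by $V$ of the toric scheme over $\mathcal A$, and its monomials are the $\q^\mu$ up to roots of unity;
\item[(ii)] for some even $m>0$, the bundle $K(\mathcal D)^m$ has a section $\mathbf s$ equal to $\Omega^m$ along $\mathcal D$.
\end{enumerate}
The models of Rapoport \cite{Ra} and Chai \cite{Cha} are of this kind once the level and the discriminant are inverted and roots of unity are adjoined.

Let $\widehat w=\frac12\widehat c_1(K(\mathcal D))$ and $\widehat c_2=\widehat c_2(T\mathcal X)$, with the invariant metrics. These metrics are smooth along $\dv\mathbf s$. So for $\widehat\beta=\widehat w^2$ or $\widehat c_2$, with curvature form $\beta$, we may define
\begin{equation}\label{prod}
\widehat w\cdot\widehat\beta=\frac1{2m}\Big[(\widehat\beta\,|\dv\mathbf s)-a\Big(\int_X\log\|\mathbf s\|^2\,\beta\Big)\Big]\in\widehat{CH}{}^1(\operatorname{Spec}\mathcal A)_{\mathbb Q}.
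\end{equation}
This is the product of \cite{BKK}, for the logarithmic tangent bundle, written out by means of $\mathbf s$. The argument of $a$ is taken at each complex embedding of $\mathcal A$. We set
\[
RR_k=\frac{k(k+1)(k+2)}6\,\widehat w^3+\frac{k+1}{12}\,\widehat w\cdot\widehat c_2+a\Big(2\varrho\,(k+1)\int_Xw^2\Big).
\]
This is the expression given by \cite{GS} for a compact quotient of $\HH^2$.

\begin{thm}[Arithmetic Riemann--Roch theorem]\label{thmB}
For every even $k\ge0$,
\[
\widehat c_1(\lambda_k,h_Q^{\hyp})=RR_k-a\Big(\sumc\delta_k\Big).
\]
\end{thm}

Let $t_k$ be the torsion per unit volume of $K\otimes\omega^k$ on $\HH^2$ (see Proposition \ref{large}). It depends only on $k$.

\begin{cor}[Arithmetic Hilbert--Samuel theorem]\label{corHS}
As $k\to\infty$ through even integers,
\[
\widehat c_1(\lambda_k,h_{L^2})=RR_k+a\Big(t_k\vol X-\sumc\big[(k+1)\zeta_+'(0)+2\zeta_+(0)\log k!\big]+O(e^{-c\sqrt k})\Big).
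\]
\end{cor}

\begin{rem}
a) By Shimizu \cite{Sh} and Hirzebruch \cite{Hi}, a cusp contributes $\zeta_+(0)$ to the Euler characteristic; see also \cite{ADS,Mu}. Theorem \ref{thmB} shows that it contributes $\zeta_+'(0)$ to the determinant of cohomology.

b) The closest results on Hilbert modular surfaces are the following. Bruinier, Burgos Gil and K\"uhn \cite{BBK} computed $\widehat w^3$. Berman--Freixas \cite{BF} obtained the leading term of Corollary \ref{corHS}. Freixas--Sankaran \cite{FS} studied Riemann--Roch on the compact quaternionic surfaces, where \cite{GS} applies directly. We do not treat fields of higher degree, elliptic points or non-parallel weights.

c) For a curve, the bracket in Corollary \ref{corHS} would read $(k+1)\zeta'(0)+\zeta(0)\log k!$. Twelve times this number has the same factorial and $\log\pi$ terms as the constant $C_{k/2}$ of \cite{F3}.
\end{rem}

In \cite{F3} the constant is found by degenerating compact curves. We let the weight tend to infinity instead. We first show that the two sides of \eqref{main} differ by a number independent of $k$. This number is then the constant term of an expansion for large $k$, in which the torsion is local by a theorem of Finski \cite{F1}. What remains is a local functional on a periodic polygon. It vanishes because it vanishes on compact toric surfaces.

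Section 2 studies the heat kernel on a cusp, proves Theorem \ref{thmT} and constructs the caps. Section 3 proves Theorems \ref{thmA}, \ref{thmB} and Corollary \ref{corHS}.

\textbf{Notation.} We follow the conventions of \cite{GS}. Thus $dd^c=\frac i{2\pi}\partial\db$, the K\"ahler form is $\frac i{2\pi}\sum\langle\partial_a,\partial_b\rangle dz_a\wedge d\bar z_b$, and the volume form is half its square. Metrics are squared norms. The Laplacian is $\Delta=(\db+\db^*)^2$, the operator $\N$ is the degree, and $\PP$ is the projection on $\ker\Delta$. The \emph{height} of a point in a cusp is $\log\Nm y$. We write $R=\log\varepsilon$, $\nu=(k+1)/2$, and
\[
g_t(a)=\frac{e^{-t\nu^2-a^2/4t}}{\sqrt{4\pi t}},\qquad
\cT[f]=-\frac d{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^\infty(f(t)-f(\infty))\,t^{s-1}dt .
\]
On a compact manifold the torsion is $\cT[\Str\N e^{-t\Delta}]$.

\section{Hilbert cusps and metrics on them}

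Section 2.1 contains the computations on the model cusp. In Section 2.2 we transfer them to $X$. Section 2.3 describes the caps.

\subsection{Heat kernel of the model cusp}

Let $W=M\rtimes V\backslash\HH^2$. We multiply the metric of $K$ by $(\Nm y)^k$, for a real $k\ge0$. Put $\rho_j=\log y_j$. On $M\backslash\HH^2$, in unitary frames, the Fourier mode $\mu$ of the Dolbeault complex is the tensor product of the two complexes
\[
d=\partial_\rho+\xi/2-\nu\quad\text{on }L^2(\R,d\rho),\qquad \xi=\mu_je^{\rho},\quad j=1,2.
\]
The Laplacian of $d$ in degree $q=0,1$ is $-\partial_\rho^2+\xi^2/4-\kappa_q\xi+\nu^2$, where $\kappa_q=\nu+\frac12-q$. The Feynman--Kac formula gives its heat kernel on the diagonal:
\begin{equation}\label{FK}
p_t^q(\xi)=g_t(0)\,\mathbb E\exp\big(-t\xi^2m_2/4+t\kappa_q\xi m_1\big),\qquad m_j=\frac1t\int_0^te^{j\mathsf b(u)}du .
\end{equation}
Here $\mathsf b$ is the Brownian bridge for $\partial_\rho^2$. Since $m_1^2\le m_2$ and $1/m_2$ has all moments, $p_t^q$ is a Schwartz function of $\xi\in\R$. Let $\sigma_t=p_t^0-p_t^1$, so that $\sigma_t(0)=0$. For a Schwartz function $f$ we write
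$f^\pm(s)=\int_0^\infty(f(\xi)\pm f(-\xi))\xi^{s-1}d\xi$.

For any operator $d=\partial_\rho+m(\rho)$ and any cutoff $\chi$,
\begin{equation}\label{flux}
\partial_t\Tr\chi\big(e^{-td^*d}-e^{-tdd^*}\big)=-\Tr\big([d,\chi]\,d^*e^{-tdd^*}\big).
\end{equation}
Suppose that $m$ has non-zero, possibly infinite, limits $m_\pm$ at $\pm\infty$, attained exponentially fast. We let $\chi$ tend to $1$ and integrate from $t=\infty$, where the trace is the index. This gives Callias' formula \cite{Ca}
\begin{equation}\label{callias}
\lim_{\chi\to1}\Tr\chi\big(e^{-td^*d}-e^{-tdd^*}\big)=\tfrac12\erf(m_+\sqrt t)-\tfrac12\erf(m_-\sqrt t).
\end{equation}

\begin{lem}\label{oneD}
a) We have $\sigma_t^+(0)=\erf(\nu\sqrt t)$ and $\sigma_t^-(0)=1$.

b) If $k$ is an even integer, $p_t^{1,-}(0)=\sum_{j=1}^{k/2}e^{-tj(k+1-j)}$.

c) As $t\to0$, $p_t^{1,-}(0)=k/2+O(\sqrt t)$ and $(\sigma_t^-)'(0)=-\frac12(\log t+\gamma)+O(\sqrt t\log t)$, where $\gamma$ is Euler's constant.
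\end{lem}

\begin{proof}
Part a) is \eqref{callias}. For b), the Laplacian in degree $1$ for $k$ equals the Laplacian in degree $0$ for $k-2$, plus $k$. By a), passing from $k-2$ to $k$ therefore replaces $p_t^{1,-}(0)$ by $e^{-tk}(1+p_t^{1,-}(0))$. For $k=0$ the function $p_t^1$ is even, so $p_t^{1,-}=0$.

For c), put $\xi=\eta/\sqrt t$ in \eqref{FK}. As $m_j=1+O(\sqrt t)$ in every $L^p$, we get for $\eta>0$ and every $n$
\[
p_t^q(\xi)-p_t^q(-\xi)=\pi^{-1/2}\kappa_q\eta e^{-\eta^2/4}+O\big(\sqrt t\,\eta(1+\eta)^{-n}\big).
\]
We integrate against $d\xi/\xi$ and $\log\xi\,d\xi/\xi$, using $\kappa_1=k/2$ and $\kappa_0-\kappa_1=1$.
\end{proof}

Let $\zeta_M(s)=\sum|\Nm\mu|^{-s}$ and $L(s)=\sum\operatorname{sign}(\Nm\mu)|\Nm\mu|^{-s}$, summed over $(M^*\setminus0)/V$. Then $\zeta_+=(\zeta_M+L)/4$. We recall Hecke's unfolding argument. Let $f_1,f_2$ be Schwartz functions with $f_1(0)f_2(0)=0$. For $\operatorname{Re}s<1$,
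\begin{multline}\label{hecke}
\int_{\R^2/V}\Big[\sum_{\mu\in M^*}f_1(\mu_1y_1)f_2(\mu_2y_2)-\frac{\int f_1\int f_2}{\Nm y}\Big](\Nm y)^s\,d\rho_1d\rho_2\\
=\tfrac14\big(\zeta_Mf_1^+f_2^++Lf_1^-f_2^-\big)(s).
\end{multline}
Indeed, without the subtracted term this holds for $\operatorname{Re}s>1$ by unfolding. By Poisson summation the bracket decays rapidly as $\Nm y\to0$, which gives the continuation.

The same argument for Gaussians shows that $\zeta_+$ has polynomial growth in vertical strips and that its only pole is a simple one at $1$. For Gaussians the term $\mu=0$ produces a pole $-Rf_1(0)f_2(0)/s$. Since $f^+(s)\sim2f(0)/s$, we obtain
\begin{equation}\label{zeta0}
\zeta_M(0)=0,\qquad\zeta_M'(0)=-R,\qquad L(0)=4\zeta_+(0),\qquad L'(0)=4\zeta_+'(0)+R .
\end{equation}

\subsection{Analytic torsion, proof of Theorem \ref{thmT}}

Let $E$ be a holomorphic line bundle on $\Xb$ with a Hermitian metric over $X$. We call it \emph{admissible of weight $k\ge0$} if it has a holomorphic frame near $D$ of squared norm $(\Nm y)^k$. We consider $K\otimes E$ and the invariant K\"ahler metric.

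\begin{prop}\label{coh}
The $L^2$-cohomology of $K\otimes E$ is $H^\bullet(\Xb,K\otimes E)$. In particular, the non-zero spectrum of $\Delta$ is bounded away from $0$.
\end{prop}

\begin{proof}
On $U=U(Y)$, with $Y$ large, let $\psi=-\log(\Nm y/Y)$. The form $dd^c(\psi-\log(-\psi))$ is a complete K\"ahler form whose potential has bounded gradient. It dominates $w$ and is equivalent to $w$ near the cusp. The Donnelly--Fefferman estimate \cite{DF} holds for $(2,q)$-forms with values in a semipositive line bundle. So the Laplacian of this metric is bounded below by a positive constant for $q>0$.

Norms of $(2,q)$-forms decrease when the metric increases. Hence the Green operator gives a map $H$ of degree $-1$, bounded from $L^2(U)$ to $L^2(U(Y'))$ for all $Y'>Y$, such that
\begin{equation}\label{homot}
\db H+H\db=1-\Pi .
\end{equation}
Here $\Pi$ is the projection on holomorphic $2$-forms.

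By the Koecher principle, a holomorphic $2$-form is $L^2$ near the cusp exactly when its constant term vanishes, that is, when it extends across $D$. So the $L^2$-complex is a fine resolution of the direct image of $K\otimes E$ on the Baily--Borel compactification. The higher direct images vanish by \cite{GR}. This proves the first claim. Finite-dimensional cohomology implies that $\db$ has closed range, which gives the second.
\end{proof}

Let $\chi_r$ cut off the heights above $r$. Let $\alpha$ be a smooth function on $X$ equal to $\log\Nm y$ near the cusps.

\begin{prop}\label{heat}
The limits $\Theta(t)=\lim_r\Str(\chi_r\N e^{-t\Delta})$ and $A(t)=\lim_r\Str(\chi_r\alpha e^{-t\Delta})$ exist. As $t\to\infty$ they tend exponentially fast to $\Str(\N\PP)$ and $\Str(\alpha\PP)$. As $t\to0$, each is asymptotic to the usual local expansion, integrated over $X$, plus the sum over the cusps of, respectively,
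\begin{align}
\Theta_u(t)&=R\,g_t(0)\erf(\nu\sqrt t)-\tfrac12L(0)\,p_t^{1,-}(0),\label{Thu}\\
A_u(t)&=\tfrac14L'(0)-\tfrac14R\erf(\nu\sqrt t)^2+\tfrac12L(0)\,(\sigma_t^-)'(0).\label{Au}
\end{align}
\end{prop}

\begin{proof}
Let $S_r$ be the set of points of height in $[r,r+1]$. A unit ball of $\HH^2$ covers a point of $S_r$ at most $O(e^r)$ times. By finite propagation speed and local elliptic estimates, the traces over $S_r$ of the heat operators of $X$ and $W$ differ by
\begin{equation}\label{shell}
O\big(e^{C(r+t)-cr^2/t}\big)\qquad(r\text{ large}).
\end{equation}

The heat kernel of $W$ is a sum over $M\rtimes V$. After integration over the torus, the elements outside $M$ involve only the mode $\mu=0$, because $V$ acts freely on the other modes. The zero mode contributes $R\sum_{j\in\Z}g_t(jR)^2$ per unit height to each of the four types of forms. It therefore cancels in $\Theta$ and in $A$. The other modes have $\Delta\ge ce^{r/2}$ above the height $r/2$. For $t\ge1$ they contribute at most \eqref{shell} plus $O(e^{-r})$. For fixed $t$ their contribution decays rapidly, since $p_t^q$ is a Schwartz function. So the limits exist.

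These bounds also give $\Tr(1_{S_r}e^{-\Delta})\le C$, and
\[
\Tr(1_{S_r}\PP)\le\Tr(1_{S_r}e^{-r\Delta/C})=O(e^{-cr}).
\]
For large $t$ we use the spectral gap below the height $Ct$ and the preceding bounds above it. This proves the exponential convergence.

For small $t$, the compact part of $X$ and the identity element of $M$ give the local expansion. The terms of $M\setminus0$ may be integrated over all of $W$, with an error $O(e^{-c/t})$. By Poisson summation their sum is the bracket in \eqref{hecke}, for the function $-p_t^1\otimes\sigma_t-\sigma_t\otimes p_t^1$ in the case of $\Theta$ and for $\sigma_t\otimes\sigma_t$ in the case of $A$. We take the value of \eqref{hecke} at $s=0$ in the first case and its derivative in the second. Lemma \ref{oneD}a) and \eqref{zeta0} give \eqref{Thu} and \eqref{Au}.
\end{proof}

We attach to each cusp the function
\[
c(t)=\sum_{j\in\Z}c_j(t),\qquad c_j(t)=2\nu R\,g_t(jR)\int_t^\infty g_\tau(jR)\,d\tau .
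\]
For admissible $E$ we define the torsion $T=\cT[\Theta+\sumc c]$ and the metric $h_Q^{\hyp}=e^Th_{L^2}$. The next proof shows that for $E=\omega^k$ this agrees with the Introduction.

\begin{proof}[Proof of Theorem \ref{thmT}]
By Propositions \ref{coh}, \ref{heat} and Lemma \ref{oneD}c), it is enough to prove that
\begin{equation}\label{disc}
\Theta(t)+\sumc c(t)=\sum_{\lambda\ge0}\big(2m_2(\lambda)-m_1(\lambda)\big)e^{-t\lambda}.
\end{equation}
The product structure of $\HH^2$ gives $\db=d_1+d_2$ and $\Delta=\Delta_1+\Delta_2$, with commuting $\Delta_j$. We work on forms containing $d\bar z_2$. There the non-zero spectrum of $\Delta_1$ is the one on top-degree forms. For $k>0$ it is bounded below by $k$. For $k=0$ top-degree forms are functions. The spectrum is then contained in $\{0\}\cup[3/16,\infty)$ by Gelbart--Jacquet \cite{GJ}, and the kernel consists of the constants.

Let $G_r(\tau)=\Str(\chi_re^{-\tau\Delta_1-t\Delta_2})$ for $\tau\ge t$, with $\chi_r$ smooth. By \eqref{flux}, $G_r'(\tau)$ is a trace over a shell. The gap and the bound for the heat trace on shells give $|G_r'(\tau)|\le C(\tau-t)^{-1/2}e^{-c\tau}$, uniformly in $r$. As $r\to\infty$, only the zero mode of $W$ remains, as above. There $d_1=\partial_{\rho_1}-\nu$, and the terms with $\partial_{\rho_1}$ cancel between $j$ and $-j$. So
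\[
G_r'(\tau)\longrightarrow\sumc\nu R\sum_jg_\tau(jR)\,g_t(jR).
\]
By dominated convergence, $\lim_rG_r(t)+\frac12\sumc c(t)=\lim_rG_r(\infty)$.

In top degree $\ker\Delta_1$ has dimension at most one. Thus $e^{-t\Delta}$ is of trace class on $\ker\Delta_1$, and $\lim_rG_r(\infty)$ is its supertrace there. We add the formula with the two variables exchanged. On each eigenspace of $\Delta$, the operator $d_j$ pairs off the non-zero eigenspaces of $\Delta_j$. This gives \eqref{disc}.
\end{proof}

We now evaluate $\cT[c_j]$. Since $g_t(0)\erf(\nu\sqrt t)=\frac1\pi\int_0^\nu e^{-t(\nu^2+u^2)}du$ and $\cT[g_t(0)]=\nu$, we have
\begin{equation}\label{c0}
c_0=R\,g_t(0)\big(1-\erf(\nu\sqrt t)\big),\qquad\cT[c_0]=R\nu-\frac R\pi\int_0^\nu\log(\nu^2+u^2)\,du .
\end{equation}
For $j\ne0$ put $a=|j|R$ and $t,\tau=\frac a{2\nu}e^{v\mp u}$. Then
\[
\cT[c_j]=-\frac{\nu R}\pi\int_0^\infty\!\!\int_\R e^u\,e^{-2\nu a\cosh v\cosh u}\,dv\,du .
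\]
Write $e^u=\cosh u+\sinh u$. The first part is half of the same integral over all $u\in\R$, which is the product $-\nu R\int g_\tau(a)d\tau\int g_t(a)dt/t$. In the second part we integrate in $u$. With the Bessel function $K_0$, the result is
\begin{equation}\label{cj}
\cT[c_j]=-\frac{\varepsilon^{-2\nu|j|}}{2|j|}-\frac R{\pi a}\int_{2\nu a}^\infty K_0(u)\,du .
\end{equation}

\begin{prop}\label{large}
Let $t_k$ be the value of $\cT$ on the pointwise supertrace of $\N e^{-t\Delta}$ on $\HH^2$. As $k\to\infty$ through even integers,
\[
T_k=t_k\vol X+\sumc\big(R\nu-2\zeta_+(0)\log k!\big)+O(e^{-c\sqrt k}).
\]
The same holds, without the sum, for a compact quotient of $\HH^2$.
\end{prop}

\begin{proof}
In positive degree we have $\Delta\ge k$ and $\Delta\ge\nabla^*\nabla-1$ on $\HH^2$. The second bound and Kato's inequality give $|e^{-t\Delta}(z,z')|\le Ct^{-2}e^{t-d^2/4t}$, where $d=d(z,z')$. Together with the first, this gives the bound $Ct^{-2}e^{-(k-1)t/2}$. The geometric mean of these two bounds shows that
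\[
\int_0^\infty|e^{-t\Delta}(z,z')|\,\frac{dt}t\le Ce^{-c\sqrt k\,d}\qquad\text{for }d\ge d_0>0 .
\]

We sum over $\Gamma$. On the compact part, all $\gamma\neq1$ move points by at least $d_0$. At height $r$, the elements outside $M\rtimes V$ move points by at least $cr$, and $O(e^{r+Cd})$ of them move a given point by less than $d$. All these terms contribute $O(e^{-c\sqrt k})$. So do the terms of $M\setminus0$ over $W\setminus U(Y_1)$. The elements of $M\rtimes V$ outside $M$ cancel, as before.

Thus each cusp contributes $\cT[\Theta_u+c]$. By Lemma \ref{oneD}b), \eqref{c0} and \eqref{cj}, this is $R\nu-\frac12L(0)\log k!+O(e^{-ck})$, because $\prod_{j\le k/2}j(k+1-j)=k!$.
\end{proof}

\subsection{Toric potentials and caps}\label{seccap}

Let $P$ be a Delzant polygon for the lattice $M^*$, with rational vertices. It is defined by inequalities $l_v(x)=\langle x,v\rangle-a_v\ge0$, with $v\in M$ primitive. We allow $P$ to be compact, or to be $V$-invariant and contained in the positive quadrant.

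A \emph{potential} is a convex function $\varphi(y)$ such that $e^{-\varphi}$ is a smooth metric of positive curvature on $\mathcal O(-\sum a_vD_v)$. In the second case it is $V$-invariant and defined on the positive quadrant. The K\"ahler form is $dd^c\varphi$, and the moment map is $x=-\nabla\varphi$. It sends the volume form to the Lebesgue measure. By \cite{Gu}, the Legendre transforms $u(x)=\sup_y(-\langle x,y\rangle-\varphi(y))$ of potentials are the convex functions which are locally of the form $\sum l_v\log l_v+\text{smooth}$ and have positive Hessian on each open face.

Near a vertex $x_Q$, the function $\varphi+\langle x_Q,y\rangle$ is smooth in $r_1=|\q_1|^2$ and $r_2=|\q_2|^2$. We call $\varphi$ \emph{normal} if this function is affine in $(r_1,r_2)$ near each vertex, and affine in $r_1$ near each edge $r_1=0$. In lattice coordinates in which the edge is $x_1=a$, the last condition reads
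\begin{equation}\label{edge}
\varphi=-ay_1+\varphi_0(y_2)+e^{-y_1+\psi(y_2)}.
\end{equation}
Every potential can be made normal, without changing it where it is already normal. We replace it by its first-order Taylor polynomial in the $r_i$, first in small neighborhoods of the vertices and then in thinner neighborhoods of the edges. With cutoffs, the change is small in $C^2$ on the toric surface, so positivity is preserved.

Let $\vartheta$ be a convex function on $(0,\infty)$ which is $l\log l$ plus an affine function near $0$ and vanishes outside a small interval. We use it in two ways.

\emph{Realization of germs.} Take a germ of a normal potential at a point of $P$. Choose a small rectangle in $P$ which is a neighborhood of the point in $P$. Add $\vartheta(l_v)$ to $u$ for each new side, and make the result normal. We obtain a normal potential on a compact polygon with the given germ.

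\emph{Caps.} The intersection matrix of a cusp cycle is negative definite. So there are rational numbers $a_v>0$, invariant under $V$, which define a polygon $P$ whose normal fan is the fan of the cusp. After scaling them, we have $\partial P\subset\{\Nm x<1/Y_0\}$. The invariant metric has the potential $\varphi_{\hyp}=-\log\Nm y$, with $u_{\hyp}=-\log\Nm x-2$. We take $u=u_{\hyp}+\sum_v\vartheta(l_v)$ and make it normal. Then $\varphi=\varphi_{\hyp}$ for $\Nm y\le Y_0$. Doing this at each cusp gives an ample $\mathbb Q$-line bundle
\[
\cL=\omega\big(-\textstyle\sum a_vD_v\big)
\]
on $\Xb$ with a smooth metric. A cap $g$ is the K\"ahler metric defined by its curvature.

\section{The Quillen metric near the cusps}

In Section 3.1 we determine how the left-hand side of \eqref{main} depends on $k$. In Section 3.2 we deduce Theorem \ref{thmA} from a universality statement about toric surfaces, which is proved in Section 3.3. Section 3.4 contains the arithmetic consequences.

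\subsection{Change of the weight and of the line bundle}

\begin{prop}[Anomaly formula]\label{anom}
Let $(E,h^E)$ be admissible of weight $0$. Let $\alpha$ be as in Proposition \ref{heat}, and give $E$ the metric $e^{k\alpha}h^E$ for real $k\ge0$. Then
\[
\partial_k\log h_Q^{\hyp}=\int_X\alpha\,\ch(K\otimes E)\Td(TX)+\sumc\partial_k\delta_k .
\]
\end{prop}

\begin{proof}
After conjugation by $e^{k\alpha/2}$, the operator $\db$ varies by a bounded term. Its cohomology is constant. So the estimates of Section 2.2 are locally uniform in $k$.

Write $\alpha=\alpha'+\alpha''$. Here $\alpha'$ equals $\alpha$ below the height $r$, is a function of the height above it, and is constant above $r+1$. The variation of $\Theta$ is linear in the variation of the weight. We treat the two parts separately and let $r\to\infty$.

Up to a constant, $\alpha'$ has compact support. The usual computation \cite{BGS} shows that it contributes $t\partial_t\Str(\alpha'e^{-t\Delta})$. The constant plays no role, since $\Str e^{-t\Delta}$ is independent of $t$: its derivative is a flux as in \eqref{flux}, in which the zero mode cancels. In the limit we get $t\partial_tA(t)$.

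The bounds on shells in Proposition \ref{heat} also hold for weights which are functions of the height with bounded derivatives. By Duhamel's formula they hold for the first variation as well. So the contribution of $\alpha''$ tends to that of the zero mode of $W$. This mode is the tensor product of the de Rham complex of a circle of length $\sqrt2R$ and of a radial complex $\partial+m$, with $m=-\sqrt2\nu$. The circle has Euler characteristic zero. So the supertrace of $\N e^{-t\Delta}$ is minus the heat trace of the circle times \eqref{callias}. Adding a multiple of $\alpha''$ changes only $m_+$. Differentiating, we find
\[
\partial_k\Theta=t\partial_tA+\sumc\sum_{j\in\Z}f_j,\qquad f_j(t)=2Rt\,g_t(jR)^2=\frac R{2\pi}e^{-2t\nu^2-j^2R^2/2t}.
\]

Let $b_1\log t+b_0$ be the terms of order zero in the expansion of $A$. Then $\cT[t\partial_tA]=b_0-\gamma b_1-\Str(\alpha\PP)$. The last term is cancelled by $\partial_k\log h_{L^2}=\Str(\alpha\PP)$. The integration by parts behind this last formula is justified by the exponential decay of harmonic forms. By the local index theorem, \eqref{Au} and Lemma \ref{oneD}c),
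\[
b_0-\gamma b_1=\int_X\alpha\,\ch(K\otimes E)\Td(TX)+\sumc\tfrac14L'(0).
\]

Finally, $\cT[f_0]=\frac R{2\pi}\log(2\nu^2)$, and $\cT[f_j]=-\frac R\pi K_0(2\nu|j|R)$ for $j\ne0$. By \eqref{c0} and \eqref{cj},
\[
\cT[f_0]+\partial_k\cT[c_0]=\frac R4,\qquad\sum_{j\ne0}\big(\cT[f_j]+\partial_k\cT[c_j]\big)=\partial_k\log(1-\varepsilon^{-2\nu}).
\]
By \eqref{zeta0}, the total for one cusp is $\zeta_+'(0)+R/2+\partial_k\log(1-\varepsilon^{-2\nu})=\partial_k\delta_k$.
\end{proof}

The next statement is the analogue for our cusps of \cite[Theorem A]{F2}. The proof rotates two copies of the surface into each other over a collar. This device is familiar from relative index theory \cite{GL} and from the gluing formula for real analytic torsion \cite{Le}.

\begin{prop}\label{exc}
Let $E$ be a Hermitian line bundle on $\Xb$ with a unitary holomorphic frame on the sets $U(2Y_1)\cup D$. Then the ratio $h_Q^{\hyp}/h_Q(g)$ on the determinant of the cohomology of $K\otimes E$ does not depend on $E$.
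\end{prop}

\begin{proof}
Let $E_1,E_2$ be two such bundles. Let $\mathcal C^a$ be the sum of the $L^2$-complexes of $(K\otimes E_1,\hyp)$ and $(K\otimes E_2,g)$. Let $\mathcal C^b$ be the same sum with $g$ in both places. In the collar $\{2Y_1<\Nm y<3Y_1\}$ both consist of $\C^2$-valued forms. Let $\chi$ increase from $0$ to $1$ inside the collar, and let $\mathsf J$ generate the rotations of $\C^2$. On both complexes we consider
\[
d_\theta=\db+\theta\beta,\qquad\beta=\db\chi\wedge\mathsf J,\qquad0\le\theta\le\pi/2 .
\]
On $\mathcal C^b$, the unitary map $e^{\theta\chi\mathsf J}$ conjugates $d_\theta$ to $\db$. For $\theta=\pi/2$, it maps $\mathcal C^a$ onto the sum of $(K\otimes E_1,g)$ and $(K\otimes E_2,\hyp)$. It is therefore enough to show that the Quillen metrics of $\mathcal C^a$ and $\mathcal C^b$ have the same derivative in $\theta$.

\textbf{Step 1.} We compare the two complexes. Let $U=U(4Y_1)$. On the first summand, take the homotopy $H$ of \eqref{homot} on $U$, and a cutoff $\chi_1$ supported in $U$ and equal to $1$ on $U(5Y_1)$. Put $\mathsf K=\chi_1H$ on this summand and $\mathsf K=0$ on the other. On the first summand the operator
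\[
\pi=1-d_\theta\mathsf K-\mathsf Kd_\theta=1-\chi_1+\chi_1\Pi-\db\chi_1\wedge H
\]
takes its values in forms which are holomorphic $2$-forms on $U(5Y_1)$. The $L^2$-norm of such forms does not depend on the metric. So $\pi$ is a bounded chain map $\mathcal C^a\to\mathcal C^b$.

The set $U(5Y_1)\cup D$ is strictly pseudoconvex. By \cite{GR} and the $\db$-Neumann theory \cite{FK}, it carries a homotopy \eqref{homot} for the metric $g$. With a cutoff equal to $1$ on $U(Y_0)\cup D$, the same formula defines a chain map $\iota:\mathcal C^b\to\mathcal C^a$. It fixes the image of $\pi$. Hence
\begin{equation}\label{iota}
\iota\pi=1-d_\theta\mathsf K-\mathsf Kd_\theta,\qquad\beta\mathsf K=0,\qquad\beta\iota=\beta,\qquad\pi\beta=\beta .
\end{equation}

As in Proposition \ref{coh}, both complexes resolve the same sheaf, so $\pi$ and $\iota$ are isomorphisms on cohomology. Choose cocycles of $(\mathcal C^b,\db)$ which form a basis of the cohomology and which, on $U$, are holomorphic in degree $0$ and zero in positive degree. Transport them by $e^{-\theta\chi\mathsf J}$. This gives a map $\upsilon_\theta$ from a fixed graded space $\mathsf H$ to the cocycles of both complexes, and $\pi,\iota$ fix $\upsilon_\theta$ and $\dot\upsilon_\theta$. In particular the cohomology does not jump, and the spectral gaps are uniform in $\theta$.

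\textbf{Step 2.} We compute the variation on either complex. Let $G=d_\theta^*\Delta^{-1}(1-\PP)$. Duhamel's formula gives $\partial_\theta\Theta=-2t\operatorname{Re}\Str(\beta d_\theta^*e^{-t\Delta})$. This is a true trace, because $\beta$ has compact support. It is $O(t^\infty)$ as $t\to0$, because in the collar $d_\theta$ is gauge equivalent to a scalar operator and $\Tr\mathsf J=0$. So
\[
\partial_\theta T=2\operatorname{Re}\lim_{t\to0}\Str(\beta Ge^{-t\Delta}).
\]
Let $\upsilon^*$ be the map to $\mathsf H$ which factors through $\PP$ and satisfies $\upsilon^*\upsilon=1$. The harmonic representative of $\upsilon$ is $\upsilon-d_\theta G\upsilon$. Differentiating it gives
\[
\partial_\theta\log h_{L^2}(\upsilon)=2\operatorname{Re}\Str\big((\dot\upsilon-\beta G\upsilon)\upsilon^*\big).
\]

Consider the acyclic cone $\mathcal C\oplus\mathsf H[1]$ and the operators
\[
\tilde d=\begin{pmatrix}d_\theta&\upsilon\\0&0\end{pmatrix},\quad
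\tilde G=\begin{pmatrix}G(1-\upsilon\upsilon^*)&0\\\upsilon^*&0\end{pmatrix},\quad
\tilde R_t=\begin{pmatrix}e^{-t\Delta}&-\int_0^te^{-\tau\Delta}d_\theta^*\upsilon\,d\tau\\0&1\end{pmatrix}.
\]
Then $\tilde G$ is a contraction, that is, $\tilde d\tilde G+\tilde G\tilde d=1$. The operator $\tilde R_t$ is a chain map. With $\tilde\beta=\partial_\theta\tilde d$, the two formulas above combine to
\begin{equation}\label{var}
\partial_\theta\log h_Q(\upsilon)=2\operatorname{Re}\lim_{t\to0}\Str(\tilde\beta\tilde G\tilde R_t).
\end{equation}
Here $\tilde G$ may be replaced by any bounded contraction. Indeed, two contractions differ by a commutator with $\tilde d$. This commutator contributes nothing, since $\tilde\beta$ anticommutes with $\tilde d$ and $\tilde R_t\tilde\beta$ is of trace class.

\textbf{Step 3.} Extend $\pi,\iota$ by the identity of $\mathsf H$ and $\mathsf K$ by zero. By \eqref{iota}, $\mathsf K+\iota\tilde G^b\pi$ is a contraction of the cone of $\mathcal C^a$. With this choice, the supertrace in \eqref{var} for $\mathcal C^a$ is $-\Str(\tilde G^b\pi\tilde R^a_t\tilde\beta)$. For $\mathcal C^b$ it is $-\Str(\tilde G^b\tilde R^b_t\tilde\beta)$.

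The difference $\pi\tilde R_t^a\tilde\beta-\tilde R_t^b\tilde\beta$ tends to zero in trace norm. For the entry $\beta$ this follows from finite propagation speed, since the collar is at positive distance from $U$. For the finite-rank entry $\dot\upsilon$ it follows from $\pi\dot\upsilon=\dot\upsilon$. So the two derivatives agree.
\end{proof}

Let $\Lambda(k)$ denote the left-hand side of \eqref{main}. Apply Proposition \ref{anom} between the metrics $h_0^k$ and $h^k$ on $\omega^k$, and Proposition \ref{exc} to $(\omega^k,h_0^k)$ and the trivial bundle. We get
\begin{equation}\label{Lam}
\Lambda(k)=\Lambda(0)+I(k)+\sumc(\delta_k-\delta_0).
\end{equation}
The function $I(k)$ is a polynomial which vanishes at $0$. It remains to find $\Lambda(0)$.

\subsection{Large weights, proof of Theorem \ref{thmA}}

From now on $k\to\infty$ through the multiples of an even integer for which the polygons $kP$ are integral. We write $\operatorname{CT}$ for the constant term of an asymptotic expansion in powers of $k$ and $\log k$.

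We use the following theorem of Finski \cite[Theorem 1.1]{F1}. For a positive line bundle $\cL$ on a compact K\"ahler surface, the torsion of $K\otimes\cL^k$ has an expansion in the terms $k^{2-i}\log k$ and $k^{2-i}$, whose coefficients are integrals of local densities. These densities are Mellin transforms of the heat coefficients of \cite{DLM}. When the K\"ahler form is $c_1(\cL)$, the densities of index $i$ are universal polynomials in the curvature tensor and its covariant derivatives, of the same weight as the $i$-th power of the curvature. Let $\tau$ be the density of the constant term. By Proposition \ref{large} for a compact quotient, the densities of the invariant metric give the expansion of $t_k$.

Let $\varphi$ be a normal potential on $P$. For $\mu$ in the interior of $kP$, the squared norm of $\q^\mu\Omega$ as a section of $K\otimes\cL^k$ is
\[
Z_k(\mu)=\int e^{-\langle\mu,y\rangle-k\varphi(y)}\,dy .
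\]
For a smooth function $f$ on $P$ with compact support we define
\begin{equation}\label{Adef}
\mathsf A_\varphi(f)=\operatorname{CT}\sum_{\mu\in\operatorname{int}kP}f(\mu/k)\log Z_k(\mu)+\int_Pf\tau\,dx .
\end{equation}

The expansion exists and depends only on the potential near the support of $f$. Indeed, by convexity $Z_k(\mu)$ depends, up to a factor $1+O(e^{-ck})$, only on $\varphi$ over a neighborhood of $\mu/k$. In the interior, Laplace's method expands $\log Z_k$, and the sum equals the integral up to $O(k^{-\infty})$. Near an edge, \eqref{edge} gives, with $n=\mu_1-ka\geq1$,
\[
Z_k(\mu)=\Gamma(n)\,k^{-n}\int e^{-\mu_2y_2-k\varphi_0(y_2)-n\psi(y_2)}\,dy_2\cdot\big(1+O(e^{-ck})\big).
\]
The last integral has a Laplace expansion whose coefficients are smooth in $\mu/k$ up to the edge. Near a vertex, $\log Z_k$ is $\log\Gamma(n_1)+\log\Gamma(n_2)$ plus a function affine in $\mu$. In both cases the formulas of Stirling and Euler--Maclaurin give the expansion of the sum.

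Let $B_\varphi(f)$ be defined by \eqref{B}, with $f$ composed with the moment map inserted in each term. Set $\Phi_\varphi=\mathsf A_\varphi-B_\varphi$. For $V$-invariant data we take sums and integrals modulo $V$. For the invariant metric, $\mathsf A_{\hyp}(f)$, $B_{\hyp}(f)$ and $\Phi_{\hyp}(f)$ denote the integrals of the interior densities over the whole quadrant modulo $V$.

\begin{thm}[Universality]\label{univ}
Let $\varphi$ be the potential of a cap. Let $f$ be a smooth function of $\Nm x$ which is $1$ near $\{\Nm x\le1/Y_0\}$ and $0$ for large $\Nm x$. Then $\Phi_\varphi(f)=\Phi_{\hyp}(f)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmA}]
We compare the determinants for $K\otimes\omega^k$ and $K\otimes\cL^k$. Step 1 treats the smooth Quillen metrics, and Step 2 the $L^2$-metrics. In Step 3 we take constant terms.

\textbf{Step 1.} Let $\mathcal F$ be the quotient of $K\otimes\omega^k$ by $K\otimes\cL^k$. In the frame $\Omega$ it is a sheaf on the quotient by $V$ of a toric scheme over $\Z$. Its \v Cech complex for the vertex charts splits over the orbits of $V$ in $M^*$. The summand of $\mu$ is the cochain complex of the union of the edges with $\langle\mu,v\rangle\le ka_v$, relative to the union of those with $\langle\mu,v\rangle\le0$. By convexity both unions are intervals.

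If $\mu\notin M_+^*$, they are two half-lines of the same direction or both the whole line, and the summand is acyclic. If $\mu\in M_+^*$, the second is empty. The first is then bounded, and it is non-empty exactly when $\mu\notin\operatorname{int}kP$. So the cohomology of $\mathcal F$ over $\Z$ is free and lies in degree $0$. A basis is given by the orbits of $\q^\mu$ with $\mu\in M_+^*\setminus\operatorname{int}kP$.

By Kodaira vanishing, $K\otimes\cL^k$ and therefore $K\otimes\omega^k$ have no higher cohomology. Let $S'\subset S$ be their spaces of sections. Let $\upsilon'$ generate $\det S'$, and let $\upsilon\in\det S$ be its product with the above basis. We claim that
\begin{equation}\label{poly}
\log h_Q(g,h_0^k)(\upsilon)-\log h_Q(g,\cL^k)(\upsilon')\quad\text{is a polynomial in $k$ vanishing at $0$.}
\end{equation}

To see this, give the bundles $\mathcal O(D_v)$ smooth metrics and remove one copy of one $D_v$ at a time. By Bismut--Lebeau \cite[Theorem 0.1]{BL}, for a Hermitian line bundle $E$, the logarithm of the ratio of the Quillen metrics on $\lambda(E)$ and $\lambda(E(-D_v))\otimes\lambda(E|_{D_v})$ is the integral of $\ch(E)$ against a current independent of $E$. So it is a polynomial in $k$ and in the multiplicities of the $D_{v'}$ in $E$. By \cite{GS} on $\mathbb P^1_\Z$, the same is true of the logarithm of the Quillen norm of the integral generator of $\lambda(E|_{D_v})$. The product of these generators is the integral generator for $\mathcal F$.

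Summing a polynomial over the multiplicities from $0$ to $ka_v-1$ gives a polynomial in $k$ vanishing at $0$. The final change of metric on $\cL^k$ is also such a polynomial, by \cite{BGS}. This proves \eqref{poly}.

\textbf{Step 2.} For the invariant metric, $Z_k^{\hyp}(\mu)=(k!)^2(\Nm\mu)^{-k-1}$. The squared norm of a form over $U(Y)$ is $\sum_{\mu/V}|a_\mu|^2Z_k(\mu;Y)$, where the $a_\mu$ are its Fourier coefficients and $Z_k(\mu;Y)$ is the part of $Z_k(\mu)$ over $\Nm y>Y$. Put $b=1/(200Y_1)$. The following two estimates hold for both metrics.

(a) If $\Nm\mu\le bk^2$, the part of $Z_k(\mu)$ over $\Nm y\le2Y_1$ is $O(e^{-ck})Z_k(\mu)$. Indeed, there the smaller of the numbers $\mu_jy_j$ is at most $k/10$. Doubling the corresponding $y_j$ multiplies the integrand by at least $2^ke^{-k/10}$.

(b) If $\Nm\mu\ge bk^2/2$, then $Z_k(\mu;Y_0)=O(e^{-ck})Z_k(\mu;Y_0/4)$. Indeed, let $\Nm y=Y_0$. Then $\langle\mu,y\rangle\geq2k\sqrt{bY_0/2}\geq30k$. By convexity, the derivative of $\varphi(uy)$ in $u$ is at least $-4$ for $u\ge1/2$. So the integrand decreases along each ray at a rate at least $26k$.

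Call $\mu$ \emph{low} if $\Nm\mu\le bk^2$. Let $S''\subset S'$ be the space of forms whose low coefficients vanish at all the cusps. By (b), the two norms on $S''$ agree up to a factor $1+O(e^{-ck})$.

Next, the low coefficients identify $S/S''$ and $S'/S''$ with coordinate spaces, and the quotient norms are $\sum|a_\mu|^2Z_k(\mu)$ up to such a factor. The lower bound follows from (a). For the upper bound, take prescribed low coefficients and cut off the corresponding series between $Y_1$ and $2Y_1$. By (a), its $\db$ is exponentially small. H\"ormander's estimate corrects it by an exponentially small section. The correction is holomorphic on $U(2Y_1)$, so by (a) it changes the low coefficients by an exponentially small amount. Iterating gives a form with exactly the prescribed coefficients.

All dimensions are $O(k^2)$. Let $f$ be a function of $\Nm x$ equal to $1$ below $b/2$ and to $0$ above $b$. By (b), $Z_k=Z_k^{\hyp}(1+O(e^{-ck}))$ wherever $f(\mu/k)\ne1$. We conclude that
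\begin{multline}\label{gram}
\log h^{\hyp}_{L^2}(\upsilon)-\log h_{L^2}(g,\cL^k)(\upsilon')\\
=\sumc\Big[\sum_{M_+^*/V}f(\mu/k)\log Z_k^{\hyp}(\mu)-\sum_{\operatorname{int}kP/V}f(\mu/k)\log Z_k(\mu)\Big]+o(1).
\end{multline}

\textbf{Step 3.} We apply Mellin inversion to the first sum in \eqref{gram}. The pole of $\zeta_+$ at $1$ gives the integral $k^2\int f(x)\log Z_k^{\hyp}(kx)\,dx$. The pole of the Mellin transform of $f$ at $0$ gives
\[
2\zeta_+(0)\log k!+(k+1)\zeta_+'(0).
\]
The remainder is $O(k^{-\infty})$. We add the difference of the torsions, given by Proposition \ref{large} and by Finski's theorem. The terms with $\log k!$ cancel, and $(k+1)\zeta_+'(0)+R\nu=\delta_k+o(1)$. The two metrics agree where $f\neq1$. Therefore
\[
\operatorname{CT}\Big[\log h_Q^{\hyp}(\upsilon)-\log h_Q(g,\cL^k)(\upsilon')-\sumc\delta_k\Big]=\sumc\big(\mathsf A_{\hyp}(f)-\mathsf A_\varphi(f)\big).
\]
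By \eqref{Lam} and \eqref{poly}, the bracket is a polynomial in $k$ with constant term $\Lambda(0)-\sumc\delta_0$. By Theorem \ref{univ}, the right-hand side is $\sumc(B_{\hyp}-B_g)$. Substituting the resulting value of $\Lambda(0)$ in \eqref{Lam} gives \eqref{main}.
\end{proof}

\subsection{Toric surfaces, proof of Theorem \ref{univ}}

We use the theorem of Gillet--Soul\'e \cite[Theorem 7]{GS} in the following form. Let $\mathcal X$ be regular, projective and flat of relative dimension two, with smooth generic fiber. For a K\"ahler metric and a smooth Hermitian line bundle $E$, put $\widehat\kappa=\widehat c_1(K)$ and $\widehat e=\widehat c_1(E)$. Then
\begin{equation}\label{ARR}
\widehat c_1\big(\lambda(K\otimes E),h_Q\big)=\frac{\widehat\kappa\,\widehat c_2}{24}+\widehat e\Big(\frac{\widehat\kappa^2+\widehat c_2}{12}+\frac{\widehat e\,\widehat\kappa}4+\frac{\widehat e^2}6\Big)+a\Big(\varrho\int\Big(\frac{\kappa^2}2+\kappa e\Big)\Big).
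\end{equation}

For a torus-invariant metric, the tangent bundle along $D_v$ is the orthogonal sum $TD_v\oplus N_v$, and this splitting is defined over $\Z$. We represent $\widehat c_1(TD_v)$ by the vector field $\q\,\partial/\partial\q$, which vanishes at the two vertices. This gives
\begin{equation}\label{c2D}
\sum_v(\widehat c_2|D_v)=-a\Big(\sum_v\int_{D_v}\log J_v\;c_1(N_v)+\sum_Q\log J_Q\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{univ}]
We show in turn that $\Phi$ vanishes on compact polygons, that its interior density is a divergence, and that the resulting boundary term is a sum over the edges of a function which has to be zero. The distribution $\Phi_\varphi$ is local, and it is natural under $x\mapsto\gamma x+x_0$ for $\gamma\in SL_2(\Z)$ and rational $x_0$.

\textbf{Step 1.} Let $P$ be compact. It defines a smooth toric scheme over $\Z$. The cohomology of $K\otimes\cL^k$ is free on the monomials $\q^\mu\Omega$ with $\mu\in\operatorname{int}kP$, and these are orthogonal. So $\mathsf A_\varphi(1)$ is the constant term of $\log h_Q$ on the integral generator of $\lambda(K\otimes\cL^k)$. By \eqref{ARR} this is a polynomial in $k$, and its constant term is the value for $E$ trivial. We represent $\widehat\kappa$ by $\Omega$, whose divisor is $-\sum D_v$. By \eqref{c2D}, this value is $B_\varphi(1)$. Hence
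\begin{equation}\label{cpt}
\Phi_\varphi(1)=0\qquad\text{for every compact }P.
\end{equation}

\textbf{Step 2.} In the interior of $P$ we have $\Phi_\varphi=\mathsf L(u)\,dx$. Here $\mathsf L$ is a universal polynomial in the derivatives of $u$ and the entries of $(\operatorname{Hess}u)^{-1}$, plus a term $\log J$ times such a polynomial. It is a scalar under $GL_2(\R)$, except that $\log J=-\log\det\operatorname{Hess}u$ is shifted by a constant.

Replace $u$ by $tu$. The Laplace coefficient in \eqref{Adef} is multiplied by $t^{-2}$, since it is the coefficient of $k^{-2}$ in an expansion which depends only on $ku$. The metric is locally rescaled by $t$ and the measure $dx$ is unchanged. So the densities $\tau$, $c_2$ and $c_1^2$ are also multiplied by $t^{-2}$. Finally, $\log J$ is shifted by $-2\log t$. If $\mathsf D$ denotes the derivative at $t=1$, we obtain $(\mathsf D+2)^2\mathsf L=0$.

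Every germ is realized on a compact polygon. So \eqref{cpt} implies that the Euler--Lagrange expression of $\mathsf L$ vanishes. Integration by parts then writes every variation of $\mathsf L$ as the divergence of a natural vector field. In particular $\mathsf D\mathsf L=\dv\eta_0$. Consequently
\[
\mathsf L=-\tfrac14(\mathsf D+4)\mathsf D\mathsf L=\dv\eta,\qquad\eta=-\tfrac14(\mathsf D+4)\eta_0 .
\]
The vector field $\eta$ is a universal polynomial in $u$, its derivatives, the inverse Hessian and $\log J$. It is covariant in the same sense as $\mathsf L$.

For $u_{\hyp}$, covariance under diagonal matrices shows that $\eta_j$ is $x_j$ times a polynomial in $\log\Nm x$. The flux of $\eta$ through $\{\Nm x=c\}/V$ therefore tends to zero with $c$. Thus
\begin{equation}\label{hypflux}
\Phi_{\hyp}(f)=-\int\eta\cdot\nabla f\,dx .
\end{equation}

\textbf{Step 3.} Take a germ of a normal potential along $\partial P$. Let $\chi$ be equal to $1$ near $\partial P$ and supported in a thin collar, and put
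\[
\Psi=\Phi_\varphi(\chi)+\int\eta\cdot\nabla\chi\,dx .
\]
By Step 2 this does not depend on $\chi$. For a cap we may take $\chi=f$. So by \eqref{hypflux} the theorem asserts that $\Psi=0$. If $P$ is compact and the germ extends to a potential on $P$, then $\Psi=\Phi_\varphi(1)=0$.

We claim that $\Psi$ does not depend on the germ. Normal germs along $\partial P$ form a convex set. A small variation is a finite sum, modulo $V$, of normal variations each supported near one point of $\partial P$. For this we use cutoffs which are functions of $y_2$ in \eqref{edge} and are constant near the vertices. By locality, each of these variations changes $\Psi$ by the same amount as in a compact polygon realizing the germ at that point. This amount is zero by \eqref{cpt}. The claim follows. In particular $\Psi=0$ for every germ on a compact polygon.

\textbf{Step 4.} For each lattice length $l$ and self-intersection number $e$, fix a germ \eqref{edge} along an edge of this type such that $\varphi+\langle x_Q,y\rangle=r_1+r_2$ near both endpoints. In suitable coordinates, this means choosing a strictly convex $\varphi_0$ equal to $e^{-y_2}$ near $+\infty$ and to $e^{y_2}-ly_2$ near $-\infty$, and a function $\psi$ with the prescribed linear behavior at both ends. These germs fit together along the boundary of any polygon.

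Fix a profile for $\chi$ in terms of the functions $l_v$. By a fixed partition of unity, cut the collar at a small distance after each vertex, where the germ is the standard one. Then
\[
\Psi=\sum_v\mathsf F(l(v),e(v))
\]
for a function $\mathsf F$ of the type of the edge alone. The argument below involves only finitely many polygons for a given cusp, so one collar width serves for all of them.

For compact polygons the sum is zero. Squares give $\mathsf F(l,0)=0$. Trapezoids give $\mathsf F(l,-e)+\mathsf F(l+en,e)=0$ for $e>0$ and all rational $l,n>0$. Hence $\mathsf F(l,e)=\mathsf F(e)$ does not depend on $l$, and $\mathsf F(-e)=-\mathsf F(e)$. Triangles give $\mathsf F(1)=0$.

Finally, cutting a corner off a trapezoid gives a pentagon with self-intersections $-e-1$, $-1$, $-1$, $e$, $0$. So $\mathsf F(e+1)=\mathsf F(e)$ for $e\geq0$. Thus $\mathsf F=0$, and $\Psi=0$ for the periodic polygon as well.
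\end{proof}

\subsection{Arithmetic intersection numbers, proof of Theorem \ref{thmB}}

\begin{proof}[Proof of Theorem \ref{thmB} and Corollary \ref{corHS}]
Choose $Y_1$ so large that $\mathbf s$ has no zeros on the sets $U(Y_1)$. The function $\log|\mathbf s/\Omega^m|^2$ is pluriharmonic there. Its average over the torus is an affine $V$-invariant function of $y$ which tends to $0$ at the cusp, so the average is zero. This function may therefore be dropped from every integral against a torus-invariant form.

We apply \eqref{ARR} to the cap $g$ and to $E=(\omega^k,h_0^k)$. We represent the first factor of each product by $\mathbf s$. On $\dv\mathbf s$ all the metrics are the invariant ones, and $\widehat\kappa=2\widehat w$. We compare each term with the same term for the invariant metrics, defined by \eqref{prod} with $\widehat\kappa=2\widehat w$. The sum of the latter terms is $RR_k$, because
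\[
\frac k3+\frac{k^2}2+\frac{k^3}6=\frac{k(k+1)(k+2)}6 .
\]

As a section of $K^m$, $\mathbf s$ has the divisor $\dv\mathbf s-m\mathcal D$. Near the cusps, $\frac1m\log\|\mathbf s\|^2$ may be replaced by $-\log J$. By assumption (i), formula \eqref{c2D} holds along $\mathcal D$. So the terms of \eqref{ARR} which do not involve $E$ exceed their invariant counterparts by $a(\sumc(B_{\hyp}-B_g))$.

The number $\int\kappa\,c_1(\omega)$ is the same in both cases, since $\omega$ is trivial on $D$. The remaining term has the form $\widehat c_1(\omega)\cdot\widehat\gamma$, where
\[
\gamma=\frac{k(\kappa^2+c_2)}{12}+\frac{k^2\kappa\,c_1(\omega)}4+\frac{k^3c_1(\omega)^2}6 .
\]
It exceeds its invariant counterpart by
\[
a\Big(\sumc\int_{U(Y_1)}\big(\log h\cdot\gamma(h)-\log h_0\cdot\gamma(h_0)\big)\Big).
\]
We may use the invariant metric on $TX$ in both forms, because $\log h_0=0$ where the cap differs from it. We differentiate along the path $h_0e^{u\alpha}$, $0\le u\le1$, and integrate by parts. The boundary term at height $r$ is $O(r^2e^{-r})$. This identifies the last expression with $a(I(k))$. Hence
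\[
\widehat c_1\big(\lambda_k,h_Q(g,h_0^k)\big)=RR_k+a\Big(I(k)+\sumc(B_{\hyp}-B_g)\Big).
\]
Multiplying a metric by $e^u$ adds $-a(u)$ to $\widehat c_1$. So Theorem \ref{thmA} gives Theorem \ref{thmB}.

Finally, $\widehat c_1(\lambda_k,h_{L^2})=\widehat c_1(\lambda_k,h_Q^{\hyp})+a(T_k)$. Corollary \ref{corHS} follows from Theorem \ref{thmB} and Proposition \ref{large}.
\end{proof}

\end{document}
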